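\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumitem}

\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\ve}{\varepsilon}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Int}{\operatorname{int}}
\newcommand{\Id}{\operatorname{Id}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Compact groups measurably determined by a vector field]{Compact groups of diffeomorphisms are measurably determined by a vector field}
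\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Turiel and Viruel proved that a finite group of diffeomorphisms of a connected manifold of dimension at least two is, up to the flow, the group of continuous automorphisms of a vector field. We solve the corresponding problem for \emph{measurable} automorphisms and compact Lie groups. Let $G$ act on $M$ with orbits of codimension at least three, and suppose that the free points form a nonempty connected set. Then there is a $G$-invariant volume preserving $C^\infty$ flow $\Phi$ whose ergodic self-joinings are only the product measure and the graphs of the maps $g\circ\Phi_t$. Its measurable, continuous and smooth centralizers all equal $G\times\RR$, and its nontrivial factors are in Galois correspondence with the closed subgroups of $G$.

In particular, every closed connected manifold of dimension at least three carries a smooth volume preserving flow with minimal self-joinings.
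\end{abstract}

\maketitle

\section{Introduction}

The inverse Galois problem for vector fields starts from a group $G$ of diffeomorphisms and asks for a complete vector field whose symmetries are generated by $G$ and its own flow. The more maps one admits as symmetries, the harder the problem is. For smooth symmetries, Turiel and Viruel solved it for finite groups \cite{TV1} and for tori \cite{TV2}, and Mundet i Riera \cite{MU} showed that generic invariant gradient fields solve it for finite groups on closed manifolds. Connected compact groups with a free point are described by two vector fields in \cite{TV4}. In \cite{TV3}, which is our starting point, finite groups are determined within the group of all homeomorphisms.

These constructions use gradient-like dynamics, and their rigidity comes from continuity at sources and limit sets. It disappears once measurable maps are admitted, since wandering trajectories can then be shifted independently. Yet the measurable category is where the name of the problem has a literal meaning. By Veech \cite{VE2} and del Junco and Rudolph \cite{JR}, if every ergodic self-joining of a system is the product measure or a graph, then its nontrivial factors correspond to the compact subgroups of its centralizer. Such systems are called \emph{simple}. We show that a given compact group action can be realized as the Galois group of a smooth simple flow on the given manifold.

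\begin{theorem}\label{main}
Let $G$ be a compact Lie group acting smoothly on a connected manifold $M$, with $\dim M\geq\dim G+3$. Assume that the set $M_0$ of points with trivial isotropy is nonempty and connected. Then there exist a $G$-invariant smooth probability measure $\mu$ and a complete $G$-invariant vector field $X$, whose flow $\Phi$ preserves $\mu$, such that:
\begin{enumerate}[label={\rm(\alph*)}]
\item $(\Phi,\mu)$ is weakly mixing;
\item $\mu$ is the only $\Phi$-invariant probability measure that vanishes on $X^{-1}(0)$;
\item the ergodic self-joinings of $(\Phi,\mu)$ are $\mu\times\mu$ and the graphs of the maps $g\circ\Phi_t$, $(g,t)\in G\times\RR$.
\end{enumerate}
If $M$ is compact, $\mu$ can be any prescribed $G$-invariant smooth probability measure.
\end{theorem}

Let $\Aut_\mu(X)$ be the group of invertible nonsingular transformations of $(M,\mu)$, modulo null sets, that commute with $\Phi$. Let $\Aut_0(X)$ be the group of homeomorphisms that commute with $\Phi$.

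\begin{corollary}\label{galois}
For the vector field of Theorem \ref{main}, the map $(g,t)\mapsto g\circ\Phi_t$ is an isomorphism of $G\times\RR$ onto $\Aut_\mu(X)$, and also onto $\Aut_0(X)$. Every Borel bijection of $M$ commuting with $\Phi$ agrees almost everywhere with some $g\circ\Phi_t$. The map $K\mapsto M/K$ is a bijection from the closed subgroups of $G$ onto the nontrivial measurable factors of $(\Phi,\mu)$.
\end{corollary}

To our knowledge the result is new even when $G$ is trivial. Ergodic smooth flows exist on all closed connected manifolds of dimension $\geq3$ by Anosov \cite{AN}. The examples of smooth flows with minimal self-joinings that we know live on special manifolds: certain horocycle flows \cite{RA} and certain singular flows on surfaces \cite{FL,ZH}.

\begin{corollary}\label{msj}
Every closed connected manifold of dimension $\geq3$, with any smooth probability measure, carries a measure preserving $C^\infty$ flow with minimal self-joinings. Its time-one map is a prime diffeomorphism: it has no measurable factors other than itself and a point.
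\end{corollary}

\begin{remark}\label{sharp}
For an effective action, the hypothesis on $M_0$ is necessary even for the existence of a $G$-invariant flow that is ergodic for a smooth measure. Such a flow preserves isotropy groups. So the isotropy group is constant almost everywhere, hence trivial, and the flow preserves each component of the open set $M_0$. The hypothesis holds if $G$ is connected and has a free point. It also holds if $G$ is finite, effective, and no element has a fixed hypersurface, for instance if $G$ preserves an orientation.

The number $3$ cannot be lowered, because by the Poincar\'e--Bendixson theorem $S^2$ carries no such ergodic flow. Thus surfaces and groups containing reflections, which are covered in the topological category by \cite{TV3}, lie outside Theorem \ref{main}.
\end{remark}

We build $X$ as a special flow over a map obtained by the approximation by conjugation method of Anosov and Katok \cite{AK}, as Anosov does in \cite{AN}; see also \cite{FK} for the control of all invariant measures. Joinings are classified by the shearing argument of Ratner \cite{RA}, and the passage from $M/G$ to $M$ follows \cite{JR}. The main new device is the choice of the conjugacies. They make the period of the approximating closed orbits drift exponentially, at pairwise incommensurable rates, and this forces almost every two distinct trajectories to shear, for any joining.

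\medskip
\noindent\textbf{Terminology:} Manifolds are second countable and all objects are $C^\infty$ unless otherwise stated. A smooth measure has a smooth positive density. Simplicity and minimal self-joinings refer to twofold joinings. We write $\TT=\RR/\ZZ$, and refer to \cite{HI} for Differential Topology.

\section{Some preliminary notions}

A \emph{self-joining} of $(\Phi,\mu)$ is a probability measure on $M\times M$, invariant under all $\Phi_t\times\Phi_t$, whose marginals equal $\mu$. The \emph{graph} of a measure preserving map $F$ is the image of $\mu$ by $x\mapsto(x,F(x))$. A flow has \emph{minimal self-joinings} if its ergodic self-joinings are the product and the graphs of its own maps. The Birkhoff sums $f^{(k)}$, $k\in\ZZ$, of a function over an invertible map $T$ are defined by $f^{(1)}=f$ and $f^{(k+l)}=f^{(k)}+f^{(l)}\circ T^k$.

A \emph{box} is a product of compact intervals. Maps and volume forms on a box are understood to be defined on a neighborhood of it. Two boxes of the same dimension and total volume are related by a volume preserving diffeomorphism, as one sees by integrating one coordinate after another.

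\begin{lemma}\label{boxes}
Let $O$ be a connected manifold of dimension $\geq2$ with a volume form. Let $e_0,e_1$ be two volume and orientation preserving embeddings into $O$ of a finite disjoint union of boxes of dimension $\dim O$. Then $e_1=h\circ e_0$ for some compactly supported volume preserving diffeomorphism $h$ of $O$.
\end{lemma}

\begin{proof}
The disc theorem gives a compactly supported diffeomorphism with $e_1=h\circ e_0$ near the boxes. The difference between the volume form and its pull-back has compact support in the complement of the embedded boxes, which is connected, and has integral zero. Moser's theorem \cite{MO} corrects $h$ there.
\end{proof}

The next lemma is Furstenberg's well-known averaging argument.

\begin{lemma}\label{average}
Let a compact group $K$ commute with a flow, and let $\mu$ be a $K$-invariant ergodic probability measure. A flow invariant probability measure $\mu'$ with the same image as $\mu$ in the space of $K$-orbits equals $\mu$.
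\end{lemma}

\begin{proof}
One has $\mu=\int_Kk_*\mu'\,dk$. Since $\mu$ is extremal, $k_*\mu'=\mu$ for some $k$.
\end{proof}

Given $N\geq1$, put $\Gamma=\frac1N\ZZ/\ZZ$ and $\Sigma_0=\TT^2-(\Gamma\times\{0\})$. The group $\pi_1\Sigma_0$ is free of rank $N+1$, so a basis identifies $\Hom(\pi_1\Sigma_0,G)$ with $G^{N+1}$. We call a connected component $\cK$ of this space \emph{ample} if, in some basis, it is a product of components of $G$ in which every component occurs and the identity component occurs at least twice. The following statement is proved in the Appendix.

\begin{proposition}\label{flat}
Let $\cK$ be ample and $\alpha$ irrational. There is $\varrho\in\cK$ such that, on the flat principal $G$-bundle over $\Sigma_0$ with holonomy $\varrho$, parallel transport in the constant direction $(\alpha,1)$ is an ergodic flow.
\end{proposition}

\section{Construction of the vector field}\label{construction}

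The construction has three parts. First we put coordinates on almost all of $M/G$. Then we describe a family of vector fields in these coordinates. Finally we select one of them by induction.

\subsection{A model for almost all of $M$}
By the principal orbit theorem, $M_0$ is open and has full measure. It is a principal $G$-bundle over a connected manifold $B$ of dimension $\geq3$. As $M_0$ is connected, $\pi_1B\to\pi_0G$ is onto. Let $N$ be the order of $\pi_0G$. Embed in $B$ a bouquet of $N+1$ loops that represent all the components of $G$, the identity component twice.

Put $W=\RR^{\dim B-2}$. Let $\iota\colon W\to W$ be the identity if a neighborhood of the bouquet is orientable, and the reflection $w_1\mapsto-w_1$ otherwise. Let $\sigma\in\{1,2\}$ be the order of $\iota$. Set
\[
Y=(\RR\times W)\big/\big((\theta,w)\sim(\theta+1,\iota w)\big),\qquad R_s(\theta,w)=(\theta+s,w).
\]
We give $Y$ its flat metric. The maps $R_s$ are isometries and $R_\sigma=\Id$. We also write $\Gamma$ for the subset $\{\theta\in\Gamma\}$ of $Y$.

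Let $\Sigma\subset\Sigma_0$ be the complement in $\TT^2$ of the open discs of radius $1/(10N)$ centered at the punctures. Denote by $V_0$ and $V$ the sets of points $(\theta,w,t)\in Y\times\TT$ with $(\theta,t)$ in $\Sigma_0$ and in $\Sigma$ respectively. Put $V_k=V\cap\{\|w\|\leq k\}$. Fix a $G$-invariant smooth probability measure $\mu_0$ on $M$, and give $B$ its image.

\begin{lemma}
There is an injective map $E\colon V\to B$ whose image has full measure, which on each $V_k$ is the restriction of an open embedding of $V_0$, and which sends a basis of $\pi_1V=\pi_1\Sigma_0$ to the classes of the loops of the bouquet.
\end{lemma}

\begin{proof}
Both $V_0$ and an open regular neighborhood of the bouquet are interiors of a ball with $N+1$ one-handles, and they have the same orientability. This gives an open embedding $E_1\colon V_0\to B$.

Suppose $E_k$ is defined. The set $O=B-E_k(V_k)$ is connected because $\partial V_k$ is. Choose finitely many disjoint closed balls in $O$ that miss less than $1/k$ of its measure. Some compactly supported diffeomorphism $\varphi$ of $O$ makes $\varphi(E_k(V_{k+1}-V_k))$ contain these balls. Put $E_{k+1}=\varphi\circ E_k$, and let $E=E_k$ on $V_k$.
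\end{proof}

We identify $V$ with $E(V)$. The measure of $B$ reads $m\,d\theta\,dw\,dt$, with $m$ smooth and positive up to the boundary of $V$.

The bundle $M_0|_V$ is pulled back from a bundle over $\Sigma$. This one has a flat connection, because $\Sigma$ is a disc with $N+1$ bands. On each band add to it a form $\xi\,d\chi$, where $\chi$ increases from $0$ to $1$ along the band and $\xi$ runs over a ball of the Lie algebra whose exponential is the identity component of $G$. We obtain a $C^\infty$-bounded family of flat connections whose holonomies fill an ample component $\cK$. One of them will be chosen in Section \ref{ergodic}. Until then, all bounds are taken uniformly over the family.

\subsection{Plugs and time changes}
Choose a function $k\geq0$ on $\TT^2$ that vanishes exactly on the closed discs, equals $1$ outside the band $|t|<1/5$, and has integral $1/N$ on every segment $[\frac iN,\frac{i+1}N]\times\{t\}$. Put
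\[
\psi(\theta,t)=\int_0^\theta k(\theta',t)\,d\theta',\qquad Z=\psi_\theta\,\partial_t-\psi_t\,\partial_\theta .
\]
The field $Z$ preserves area, vanishes exactly on the closed discs, and equals $\partial_t$ outside the band. A trajectory entering the band at $\theta\notin\Gamma$ passes between two discs and leaves the band at the same $\theta$. It is periodic, and its period is an integrable function of $\theta$. The other trajectories converge to zeros. We regard $Z$ as a field on $V$.

Fix nonnegative functions $b,b_0,b_1,\dots$ of $t$ with integral $1$. We take $b$ supported in $(\frac14,\frac13)$, and the $b_n$ supported in disjoint subintervals of $(\frac13,\frac23)$ placed in increasing order.

Let $\{\chi_k\}$ be a partition of unity on $W$ by compactly supported functions that are even in $w_1$. The fields $\chi_kZ/m$ and $\chi_kb_n\partial_\theta/m$ have compact support and are flat along $\partial V$. So their horizontal lifts extend by zero to smooth fields on $M$. By a diagonal choice there is a positive function $\rho=\sum c_k\chi_k$ with the following properties: $\int\rho\,dw=1$, the function $\rho/m$ is bounded, and the lifts of $\rho Z/m$ and of every $\rho b_n\partial_\theta/m$ extend by zero to smooth fields on $M$, bounded for a fixed complete metric. Let $\lambda=\rho(w)\,d\theta\,dw$, a probability measure on $Y$.

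Start with $\alpha_0=0$ and $H_0=\Id$. For $n\geq0$ we shall choose, in this order:
\begin{itemize}
\item a compactly supported $\lambda$-preserving diffeomorphism $h_{n+1}$ of $Y$, commuting with $R_{\alpha_n}$ and equal to the identity near $\Gamma$;
\item a compactly supported function $\phi_n\geq0$ on $Y$;
\item a number $\beta_n>0$.
\end{itemize}
Put $H_{n+1}=H_nh_{n+1}$ and $\alpha_{n+1}=\alpha_n+\beta_n$, and consider on $V$ the field
\begin{equation}\label{field}
\frac{\rho}{m+\rho\,b(t)\sum_n\phi_n}\Big(Z+\sum_n\beta_nb_n(t)\,(H_{n+1})_*\partial_\theta\Big).
\end{equation}
Identify $Y$ with the section $t=-1/4$. Let $T_n$ and $r_n$ be the return map and the return time on $Y-\Gamma$ when only the terms of index $<n$ are kept in \eqref{field}.

\begin{lemma}\label{model}
If each $\phi_n$ and each $\beta_n$ is small enough in terms of the previous choices, then the following hold.
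\begin{enumerate}[label={\rm(\alph*)}]
\item The horizontal lift of \eqref{field} extends by zero to a complete $G$-invariant field $X$ on $M$, which preserves a $G$-invariant smooth finite measure $\mu$.
\item $T_n=H_nR_{\alpha_n}H_n^{-1}$ converges uniformly to a $\lambda$-preserving diffeomorphism $T$. The flow $\Psi$ induced by $X$ on $B$ is, almost everywhere, the special flow over $(T,\lambda)$ under $r=\lim r_n$. The function $r$ is smooth off $\Gamma$ and bounded below by a positive constant.
\item The function $r_{n+1}-r_n-\phi_n$ is smooth on $Y$, and its $C^1$ norm on any fixed compact set is $O(\beta_n)$ as $\beta_n\to0$.
\item For every box $W'\subset W$, the map $\theta\mapsto r_n\circ H_{n+1}(\theta,\cdot)\in C^1(W')$ is integrable on $[0,\sigma]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The field $(H_{n+1})_*\partial_\theta$ differs from $\partial_\theta$ only on a compact set. So each term of the series lifts to a bounded smooth field on $M$, and the series converges in $C^\infty$ and uniformly if the $\beta_n$ are small. The function $1+(\rho/m)\,b\sum\phi_n$ is likewise smooth and bounded on $M$, and its product with $\mu_0$ is $\mu$. The field in brackets preserves $\lambda\times dt$, so $X$ preserves $\mu$. This proves (a).

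A trajectory from $y\in Y-\Gamma$ crosses the band and comes out at the same point of $Y$. It is then delayed by $\phi_n(y)$ for each $n$. Finally it crosses the supports of the $b_n$, the $n$th of which applies $H_{n+1}R_{\beta_n}H_{n+1}^{-1}$. Since $T_n=H_{n+1}R_{\alpha_n}H_{n+1}^{-1}$, we get (b) and (c). The lower bound on $r$ comes from the bound on $\rho/m$.

The function $r_0(\theta,w)$ is the integral of $m/\rho$ along the closed $Z$-orbit of $\theta$. So its $C^1(W')$ norm is at most a constant times the period of that orbit. As $r_n-r_0$ is smooth and $H_{n+1}=\Id$ near $\Gamma$, (d) follows.
\end{proof}

From now on $\mu$ is normalized to have mass $1$.

\subsection{Construction of needles}\label{needles}
Put $\ve_n=100^{-n}$. We shall have $\alpha_n=\sigma p_n/q_n$, with $p_n,q_n$ coprime and $q_n$ odd, starting from $p_0=0$, $q_0=1$. At stage $n$, a \emph{translate} of a set is its image under a power of $R_{\alpha_n}$. These powers form a group of order $q_n$, for which the strip $(0,1/q_n)\times W$ is a fundamental domain. The hypersurfaces $Nq_n\theta\in\ZZ$ cut this strip into $N$ open \emph{substrips}, whose translates miss $\Gamma$. The periods of the $n$th approximation are given by
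\[
P_n=\sum_{k=0}^{q_n-1}r_n\circ H_n\circ R_{k\alpha_n},
\]
which is smooth on the substrips. Write $\partial_1=\partial/\partial w_1$. For $n\geq1$ the induction hypothesis is the following.

\smallskip
\noindent$(I_n)$ \emph{There is a constant $C_n\geq1$ with $\Lip(H_n)\,C_n/q_n\leq\ve_n$. There are finitely many disjoint boxes in the substrips, called \emph{cells}, of total measure $\geq(1-4\ve_n)/q_n$ and as thin as we wish in the directions other than $w_1$. Each cell has diameter $\leq C_n/q_n$, and on it:}
\begin{itemize}
\item \emph{$P_n\geq q_n/C_n$, and $|\partial_1P_n|$ times the length of the $w_1$ side is $\geq\ve_n^{-2}$;}
\item \emph{each of $P_n$, $\partial_1P_n$ and $\rho$ varies by a factor less than $1+\ve_n$.}
\end{itemize}

For $n=0$ we take $h_1=\Id$ and perform only Steps 2 and 4 below.

\medskip
\noindent\emph{Step 1: the conjugacy.} Take very thin cells, each of measure $\leq\ve_n/q_n$, and bisect each of them in the $\theta$ direction. On a half-cell use the coordinates $\ell=\log P_n$ and $z=(\theta,w_2,w_3,\dots)$. By thinness, its interior contains a coordinate box $I\times Q'$ carrying all but a proportion $O(\ve_n)$ of its measure. The density $\varpi$ of $\lambda$ in these coordinates varies by a factor $1+O(\ve_n)$. Let $\varpi_0$ be its minimum on the box.

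Replace $\theta$ by $\theta_0+\int_{\theta_0}^\theta(\varpi/\varpi_0)\,d\theta$, where $\theta_0$ is the least value of $\theta$ on $Q'$. This turns $\lambda$ into $\varpi_0\,d\ell\,dz$, and it sends $I\times Q'$ onto a set containing $I\times Q'$. Its inverse is therefore a volume preserving embedding of $(I\times Q',\varpi_0\,d\ell\,dz)$ into the half-cell, along which $\log P_n=\ell$. We call the image a \emph{needle}. It fills a proportion $1-O(\ve_n)$ of the half-cell, and $P_n$ varies on it by at least $\ve_n^{-2}/2$. By thinness, its cross-sections $\{\ell=\text{const}\}$ have diameter $<q_n^{-3}/2$.

To each cell $\cC$ assign a closed interval $J$ of length $(1-\ve_n)\lambda(\cC)$, in such a way that these intervals are disjoint and $J\times W$ lies in the substrip of $\cC$. Shrinking $Q'$ by a proportion $O(\ve_n)$, we may assume that both needles of $\cC$ have measure $<|J|/2$. Shrinking the intervals $I$ slightly, we may assume that the \emph{rates} $v=|I|/|J|$ of distinct needles have irrational ratios.

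Choose boxes $Q^\pm\subset\{\pm w_1>0\}$ such that the two \emph{slabs} $J\times Q^\pm$ have the same measures as the two needles of $\cC$. Map each slab onto its needle, preserving volume and orientation, so that $\ell$ is an increasing affine function of $\theta$.

Now number the cells and their intervals as $\cC_i$, $J_i$. Choose cubes $K_1\subset K_1'\subset K_2\subset K_2'\subset\cdots$ centered at the origin of $W$, each in the interior of the next. Take $K_1$ so large that its interior contains the ball of radius $n$ and the projections of the cells, of the slabs and of the support of $H_n$.

We apply Lemma \ref{boxes} twice. First, in each substrip with the sets $J_i\times(W-\Int K_i')$ removed, we send each $J_i\times K_i$ into $\Int\cC_i$. Second, inside each cell, we move the images of the slabs onto the needles by the maps just chosen. Extend the result so that it commutes with $R_{\alpha_n}$, and call it $h_{n+1}$. It preserves every translate of a substrip, and
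\begin{gather}
h_{n+1}(J_i\times K_i)\subset\cC_i,\qquad h_{n+1}=\Id\ \text{ on }J_i\times(W-K_i'),\label{cubes}\\
P_n\circ h_{n+1}=\Pi\ \text{ on each slab},\qquad\text{where }\Pi=Ae^{v\theta}.\label{aligned}
\end{gather}
Here $v$ is the rate and $A>0$ is a constant depending on the slab.

The \emph{core} of a slab $J\times Q$ is obtained by removing a length $\ve_n|J|$ from each end of $J$, and replacing $Q$ by a box in its interior that carries a proportion $\geq1-\ve_n$ of its mass. Let $\cS_n$ be the union of the translates of all slabs, and put $\Lambda_n=1+\|r_n\circ H_{n+1}\|_{C^1(\cS_n)}$.

\medskip
\noindent\emph{Step 2: the time change.} Take
\[
\phi_n\circ H_{n+1}=c\,\zeta(\theta)\,\chi(w)\,w_1^2 .
\]
Here $\zeta\geq0$ is a bump function on $\TT$ whose support misses the projection of $\cS_n$. The function $\chi\geq0$ is compactly supported, even in $w_1$, and equal to $1$ on a cube of mass $>1-\ve_{n+1}$. By Lemma \ref{model}(d),
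\[
\bar r(w)=\frac1\sigma\int_0^\sigma(r_n+\phi_n)\circ H_{n+1}(\theta,w)\,d\theta
\]
is of class $C^1$. On the cube, the zero sets of $\partial_1\bar r$ for different values of $c$ are disjoint off $\{w_1=0\}$. So we can take $c>0$ as small as required and such that $\partial_1\bar r\neq0$ on a finite disjoint union $W'$ of boxes of mass $>1-\ve_{n+1}$. Choose $C\geq1$ with $\bar r,|\partial_1\bar r|>2/C$ on $W'$, and set $C_{n+1}=3C\ve_{n+1}^{-2}$.

\medskip
\noindent\emph{Step 3: a threshold.} Choose $\eta_n>0$ so small that, for every slab,
\begin{equation}\label{eta}
\eta_n\leq\ve_n^2|J|,\qquad 4\eta_nv\max\Pi\leq\ve_n,\qquad 6\eta_nq_n\Lambda_nC_{n+1}\leq\ve_{n+1}.
\end{equation}
We also require that changing $\theta$ by less than $\eta_n$ within a slab moves the image under $h_{n+1}$ by less than $q_n^{-3}/2$.

\medskip
\noindent\emph{Step 4: the rotation number.} Choose a very large odd $q_{n+1}$, and $p_{n+1}$ with $p_{n+1}q_n-p_nq_{n+1}=1$. This is possible because $q_n$ is odd. Then
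\[
\beta_n=\sigma/(q_nq_{n+1}).
\]

Let us check $(I_{n+1})$. Riemann sums of an integrable function converge in $L^1$ to its integral. So by Lemma \ref{model}(c),(d), as $q_{n+1}\to\infty$ the function $P_{n+1}(\theta,\cdot)/q_{n+1}$ becomes arbitrarily $C^1(W')$-close to $\bar r$, for $\theta$ in a finite union of closed intervals of relative length $>1-\ve_{n+1}$ in $(0,1/q_{n+1})$. These intervals can be chosen to avoid $\{Nq_{n+1}\theta\in\ZZ\}$. Cut their product with $W'$ into thin boxes whose $w_1$ side lies between $C\ve_{n+1}^{-2}/q_{n+1}$ and twice this number, leaving small gaps. Since $\bar r$, $\partial_1\bar r$ and $\rho$ are uniformly continuous on $W'$, these boxes satisfy $(I_{n+1})$ when $q_{n+1}$ is large.

\medskip
All later choices are taken so small that Lemma \ref{model} applies, that $\alpha=\lim\alpha_n$ satisfies $0<\alpha-\alpha_n<2\beta_n$ (so it is irrational), and that for all $n\geq1$
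\begin{gather}
\dist\big(H_n^{-1}T^ky,\,R_{k\alpha_n}H_n^{-1}y\big)\leq q_n^{-3}\qquad(y\in Y,\ |k|\leq q_n),\label{shadow}\\
\|(r-r_{n+1})\circ H_{n+1}\|_{C^1(\cS_n)}\leq\beta_n .\label{roof}
\end{gather}

\noindent\textbf{Convention.} The constants in $O(\beta_n^k)$, and the positive constants $c,c',\dots$ below, depend only on choices made before Step 4 of stage $n$. For example $1/q_{n+1}=O(\beta_n)$. Finitely many such error terms will appear for each $n$. We take $\beta_n$ so small that they are all less than $\ve_n$, $\eta_n$ and the margins between cores and slabs. The constants in $O(\ve_n)$ do not depend on $n$.

\medskip
At stage $n$ write $\tilde y=H_{n+1}^{-1}y$. If $\tilde y\in\cS_n$, let $\vartheta(y)$ and $\Pi(y)$ be the values of $\theta$ and $\Pi$ at the corresponding point of the slab. Say that $y$ is \emph{$n$-good} if $\tilde y$ lies in a translate of a core. The $n$-good points have measure $1-O(\ve_n)$, so almost every point is $n$-good for all large $n$.

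\begin{lemma}\label{drift}
Put $q=q_n$, $\beta=\beta_n$ and $f=r\circ H_{n+1}$, and take Birkhoff sums of $f$ over $R_{\alpha_{n+1}}$. Let $y_0$ be $n$-good with slab $J\times Q$, and let $k_*=\ve_n|J|/(2\beta)$. Suppose that $y$ and $T^ky$ belong to $\{T^iy_0:|i|\leq k_*\}$, with $|k|\leq2k_*$. Then:
\begin{enumerate}[label={\rm(\alph*)}]
\item $\tilde y$ lies in a translate of that slab, and $\vartheta(T^ky)=\vartheta(y)+k\beta+O(\beta^3)$;
\item if $q$ divides $k$, then $\dist(H_n^{-1}T^ky,H_n^{-1}y)\leq C_n/q$ and $\dist(T^ky,y)\leq\ve_n$;
\item $r^{(k)}(y)=f^{(k)}(\tilde y)+O(\beta^2)$;
\item $f^{(q)}=\Pi+O(\beta)$ in the $C^1$ norm, on the part of the slab at distance $\geq\ve_n|J|/4$ from its ends, and on its translates.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $2k_*\leq\ve_nq_{n+1}$ and $R_{k\alpha_{n+1}}=R_{k\alpha_n}R_{k\beta}$. So (a) follows from \eqref{shadow} at stage $n+1$. If $q$ divides $k$ then $R_{k\alpha_n}=\Id$. Hence $H_n^{-1}y$ and $H_n^{-1}T^ky$ lie in one translate of a needle, which gives (b).

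Since $\phi_n\circ H_{n+1}$ vanishes on $\cS_n$, Lemma \ref{model}(c) and \eqref{roof} give $f=r_n\circ H_{n+1}+O(\beta)$ in $C^1(\cS_n)$. In particular $\|f\|_{C^1(\cS_n)}\leq\Lambda_n$. So the error in (c) is at most $q_{n+1}\Lambda_nq_{n+1}^{-3}$. Finally $f^{(q)}=\sum_{i<q}f\circ R_{i\alpha_n}\circ R_{i\beta}=P_n\circ h_{n+1}+O(\beta)$ in $C^1$, and \eqref{aligned} gives (d).
\end{proof}

\section{$X$ is a suitable vector field}

\subsection{Ergodic properties}\label{ergodic}
We begin with the return map.

\begin{lemma}\label{base}
The only $T$-invariant probability measure on $Y$ is $\lambda$. The maps $\theta\circ H_n^{-1}\colon Y\to\TT$ converge uniformly to a map $\theta_\infty$, which is a measurable isomorphism from $(T,\lambda)$ to the rotation by $\alpha$.
\end{lemma}

\begin{proof}
Let $\varphi\geq0$ be continuous with compact support, and let $n$ be large. Fix $w$ and consider the closed curve $H_{n+1}(\theta,w)$, $0\leq\theta\leq\sigma$. Up to a proportion $O(\ve_n)$, it consists of the arcs parametrized by the intervals $J_i+k/q_n$. At most one $i$ has $w\in K_i'-K_i$, and its arcs make up a proportion $\leq\ve_n$.

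By \eqref{cubes}, each other arc either misses the support of $\varphi$ or lies in the $H_n$-image of the corresponding translate of $\cC_i$. This image has diameter $\leq\ve_n$ and measure $\geq|J_i|$, and it corresponds to $\sigma$ arcs. So the mean of $\varphi$ on the curve is at most $\int\varphi\,d\lambda+o(1)$, uniformly in $w$. By \eqref{shadow}, and because $\Lip(H_{n+1})/q_{n+1}\to0$, the same bound holds for $\varphi^{(q_{n+1})}/q_{n+1}$ uniformly on $Y$. Thus an invariant probability measure is $\leq\lambda$, and so equals $\lambda$.

The map $h_{n+1}$ changes $\theta$ by at most $1/q_n$. Hence $\theta_\infty$ exists and $|\theta_\infty-\theta\circ H_{n+1}^{-1}|=O(\beta_n)$. It preserves the measure and satisfies $\theta_\infty\circ T=\theta_\infty+\alpha$. If two $n$-good points have the same $\theta_\infty$, their values of $\theta\circ H_{n+1}^{-1}$ lie in the same interval $J_i+k/q_n$. They then lie in the $H_n$-image of one translate of $\cC_i$, so they are within $\ve_n$ of each other. Therefore $\theta_\infty$ is injective on a set of full measure.
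\end{proof}

The flow $\Psi$ and the number $\alpha$ do not depend on the connection. \emph{We now fix the connection of our family whose holonomy is given by Proposition \ref{flat}.}

\begin{proposition}\label{wm}
Parts {\rm(a)} and {\rm(b)} of Theorem \ref{main} hold.
\end{proposition}

\begin{proof}
For almost every $y$, the points $\theta(y)$ and $\theta_\infty(y)$ lie in the same component of $\TT-\Gamma$, since every $h_n$ preserves these components. Join $(\theta(y),-1/4)$ to $(\theta_\infty(y),0)$ by a horizontal segment within that component, followed by a vertical one.

Project to $\Sigma_0$ the trajectory from $y$ to $Ty$, and complete it with these paths at both ends. It passes between the same two punctures as $\theta_\infty(y)$, and its total horizontal displacement is $\alpha$. So it is homotopic to the segment from $(\theta_\infty(y),0)$ with vector $(\alpha,1)$. As the connection is flat, the return map of $\Phi$ to $M_0|_Y$ is isomorphic to the return map to $\{t=0\}$ of the flow in Proposition \ref{flat}. Hence $\Phi$ is ergodic. Moreover this return map has the form
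\[
(y,g)\mapsto\big(Ty,\,g\,\gamma(\theta_\infty(y))\big),
\]
where $\gamma\colon\TT\to G$ is constant on each of the $N+1$ intervals cut out by $\Gamma$ and $-\alpha$.

Suppose $F$ is an eigenfunction of $\Phi$ with frequency $\omega\neq0$. By ergodicity $|F|$ is constant and $F\circ g=\chi(g)F$ for a character $\chi$ of $G$. Restricting to the section, we find a measurable $\varphi\colon Y\to S^1$ with
\[
(\varphi\circ T)\cdot\chi(\gamma\circ\theta_\infty)=e^{i\omega r}\varphi .
\]
By \eqref{shadow}, $T^{q_n}\to\Id$ uniformly, so $\varphi\circ T^{q_n}\to\varphi$ in measure. Any $q_n$ consecutive points of an orbit of the rotation by $\alpha$ are within $1/q_n$ of equally spaced points. So the number of them in a given interval takes boundedly many values, and so does the product of $\chi\circ\gamma$ over these points. Iterating the equation $q_n$ times, we see that $e^{i\omega r^{(q_n)}}$ concentrates near a bounded number of points of the circle.

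But on each core $r^{(q_n)}=\Pi+O(\beta_n)$ by Lemma \ref{drift}. There $\Pi$ sweeps, with almost constant speed, an interval whose length tends to infinity. So $e^{i\omega r^{(q_n)}}$ becomes equidistributed on the circle. This contradiction proves (a).

Let $\mu'$ be an invariant probability measure vanishing on $X^{-1}(0)$. Its image in $B$ is carried by $\Int V$. By Poincar\'e recurrence almost every trajectory crosses $Y$ infinitely often in both directions. So this image is induced by a $T$-invariant measure on $Y$, which is finite because $r$ is bounded below. By Lemma \ref{base}, $\mu'$ and $\mu$ have the same image in $B$. Lemma \ref{average} gives (b).
\end{proof}

\subsection{Linked points}
Two $n$-good points $y,y'$ are \emph{$n$-linked} if $\tilde y$ and $\tilde y'$ lie in translates of the same slab and $|\vartheta(y)-\vartheta(y')|<\eta_n$. In this case let $j_n=j_n(y,y')$ be the integer with $|j_n|<q_n/2$ for which $R_{j_n\alpha_n}\tilde y$ and $\tilde y'$ lie in the same translate. By Steps 1 and 3,
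\begin{equation}\label{close}
\dist\big(H_n^{-1}y',\,R_{j_n\alpha_n}H_n^{-1}y\big)<q_n^{-3}.
\end{equation}

\begin{lemma}\label{linked}
\begin{enumerate}[label={\rm(\alph*)}]
\item If $y,y'$ are $n$-linked and $(n+1)$-linked, then $|j_{n+1}|\beta_n<2\eta_n$ and $j_{n+1}\equiv j_n\pmod{q_n}$.
\item If $y,y'$ are $(n-1)$-linked and $n$-linked, then $|r^{(j_n)}(y)|\leq\ve_n\Pi(y)$. Moreover $|r^{(j_n)}(\hat y)-r^{(j_n)}(y)|\leq\ve_n$ whenever $\dist(H_n^{-1}\hat y,H_n^{-1}y)\leq C_n/q_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $j=j_{n+1}$. By \eqref{close} at stage $n+1$, the point $R_{j\alpha_n}R_{j\beta_n}\tilde y$ is within $O(\beta_n^3)$ of $\tilde y'$. So $R_{j\beta_n}\tilde y$ lies in a translate of the slab of $\tilde y$, and its $\vartheta$ coordinate is within $2\eta_n$ of $\vartheta(y)$.

Modulo translates, the $R$-orbit of $\tilde y$ has period $\sigma/q_n$ and crosses this slab once per period. When $\sigma=2$ this holds because $Q^\pm\cap\iota Q^\pm=\emptyset$. Since $|j\beta_n|<\sigma/(2q_n)$, it follows that $|j\beta_n|<2\eta_n$. Then $R_{j\beta_n}\tilde y$ is in the same translate as $\tilde y$, and so $j\equiv j_n\pmod{q_n}$.

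(b) By (a) and \eqref{eta}, $|j_n|\Lambda_{n-1}\leq2\eta_{n-1}q_{n-1}q_n\Lambda_{n-1}\leq\ve_nq_n/(3C_n)$. Read through $H_n^{-1}$, the two orbit segments of length $|j_n|$ stay in $\cS_{n-1}$, because they drift by less than $2\eta_{n-1}$. By \eqref{shadow}, corresponding points are within $3C_n/q_n$ of each other. On $\cS_{n-1}$ the $C^1$ norm of $r\circ H_n$ is at most $\Lambda_{n-1}$. As $\Pi\geq q_n/C_n$, both bounds follow.
\end{proof}

\subsection{Shearing}
Let $\nu$ be an ergodic self-joining of $\Psi$. The points $x=\Psi_sy$ with $y\in Y-\Gamma$ and $0<s<r(y)$ form an open set $B^\circ$ of full measure, on which $(y,s)$ are coordinates. We call $x$ good, or a pair linked, according to the $y$ coordinates.

Let $\Omega\subset B^\circ\times B^\circ$ be a compact set of $\nu$-generic pairs with $\nu(\Omega)>0.99$. For a pair $(x,x')$ write
\[
x_u=\Psi_ux=\Psi_{s_u}y_u,\qquad 0\leq s_u<r(y_u),
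\]
and likewise for $x'$. Put $y=y_0$ and $y'=y_0'$.

A \emph{window at stage $n$} for $(x,x')$ consists of a number $L\geq1/\ve_n$, integers $i,i'\geq0$, and a set $U\subset[0,L]$ of measure $\geq L/4$, with the following property. Whenever $u\in U$ and $(x_u,x_u')\in\Omega$,
\begin{gather*}
r^{(i)}(y_u)\leq2L,\qquad\dist(T^iy_u,y_u)\leq\ve_n,\qquad\dist(T^{i'}y_u',y_u')\leq\ve_n,\\
\tfrac13\leq\big|r^{(i)}(y_u)-r^{(i')}(y_u')\big|\leq3 .
\end{gather*}

\begin{lemma}\label{ratner}
Suppose that a pair visits $\Omega$ with frequency $\nu(\Omega)$ and has windows at infinitely many stages. Then $\nu$ is the product measure.
\end{lemma}

\begin{proof}
Take a window at a late stage. For $u\in U$ with $(x_u,x_u')\in\Omega$, put $u^*=u+r^{(i)}(y_u)$ and $\tau=r^{(i)}(y_u)-r^{(i')}(y_u')$. Then
\[
x_{u^*}=\Psi_{s_u}T^iy_u,\qquad x'_{u^*}=\Psi_{s_u'+\tau}T^{i'}y_u' .
\]
By compactness of $\Omega$, $s_u<r(T^iy_u)$. So $u\mapsto u^*$ is injective. It is a piecewise translation, defined on a set of measure $\geq0.22L$, with values in $[0,3L]$. The times in $[0,3L]$ spent outside $\Omega$ have measure $\leq0.03L$. Hence for some $u$ the pair $(x_{u^*},x'_{u^*})$ is also in $\Omega$.

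Passing to the limit along a subsequence of stages, we find $(\xi,\xi')\in\Omega$ and $\tau\neq0$ with $(\xi,\Psi_\tau\xi')\in\Omega$. The latter pair is generic both for $\nu$ and for $(\Id\times\Psi_\tau)_*\nu$. So $\nu$ is invariant under $\Id\times\Psi_\tau$. Since $\Psi$ is weakly mixing, $\Psi_\tau$ is ergodic, and $\nu$ is the product.
\end{proof}

The next two lemmas supply windows. In their proofs $q=q_n$, $\beta=\beta_n$ and $\ve=\ve_n$.

\begin{lemma}\label{far}
If $x,x'$ are $n$-good and not $n$-linked, then $(x,x')$ has a window at stage $n$.
\end{lemma}

\begin{proof}
Let $v,v'$ be the rates of the two slabs. Choose $c>0$ so small that, up to the time $L_0=c/\beta$, both points return to $Y$ fewer than $k_*/2$ times, with $k_*$ as in Lemma \ref{drift} for either slab. By that lemma, as long as $kq$ stays in this range,
\[
\Pi(T^{(k+1)q}y)-\Pi(T^{kq}y)=vq\beta\;r^{(q)}(T^{kq}y)+O(\beta^2).
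\]
Sum over the $O(1/\beta)$ complete periods before time $u$. The incomplete periods contribute $O(\beta)$. We obtain, for $0\leq u\leq L_0$,
\begin{equation}\label{affine}
\Pi(y_u)=\Pi(y)+vq\beta u+O(\beta),\qquad\Pi(y_u')=\Pi(y')+v'q\beta u+O(\beta).
\end{equation}

By Dirichlet's principle there are positive integers $a,a'$, bounded independently of $\beta$, with $|a\Pi(y)-a'\Pi(y')|\leq1/2$. Put
\[
D(u)=a\Pi(y)-a'\Pi(y')+(av-a'v')q\beta u .
\]
If the slabs differ, or if $a\neq a'$, then $av-a'v'$ is one of finitely many nonzero numbers. Otherwise $D$ is constant, and $|D|\geq\eta_nv\min\Pi$ because the points are not linked. In both cases the maximum $D_0$ of $|D|$ on $[0,L_0]$ is at least some $c'>0$.

If $D_0<1$, multiply $a$ and $a'$ by $\lceil1/D_0\rceil$ and put $L=L_0$. If $D_0\geq1$, let $L$ be the first time at which $|D|=1$. In either case $L\geq c''/\beta$, the integers $a,a'$ are bounded independently of $\beta$, and the maximum of $|D|$ on $[0,L]$ lies in $[1,2]$. As $D$ is affine, $|D|\geq1/2$ on a set $U\subset[0,L]$ of measure $\geq L/4$.

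Take $i=aq$ and $i'=a'q$. By Lemma \ref{drift} and \eqref{affine},
\[
r^{(i)}(y_u)-r^{(i')}(y_u')=D(u)+O(\beta).
\]
The remaining conditions follow from Lemma \ref{drift}(b) and from the fact that $r^{(i)}(y_u)$ is bounded independently of $\beta$.
\end{proof}

\begin{lemma}\label{near}
Suppose that all pairs of $\Omega$ are $n$-linked for every $n\geq n_0$, and let $(x,x')\in\Omega$. If $n$ is large and $j_{n+1}\neq j_n$, then $(x,x')$ has a window at stage $n$.
\end{lemma}

\begin{proof}
In this proof the constants in $O(1)$ and $O(\ve)$ may depend on $\Omega$. By Lemma \ref{linked}(a), $j:=j_{n+1}=j_n+lq$ with $l\neq0$ and $|j|\beta<2\eta_n$. Let $J\times Q$ be the common slab and $v$ its rate. Put
\[
\Pi_0=\Pi(y),\qquad\delta=v\Pi_0q\beta,\qquad\kappa=\lceil1/(|l|\delta)\rceil .
\]
We show that $i=i'=\kappa q$, $L=\kappa\Pi_0$ and $U=[0,L]$ form a window.

Note that $\Pi_0\geq q/C_n\geq1/\ve$. Since $|l|q\leq2|j|$, \eqref{eta} gives $|l|\delta\leq\ve$, and hence
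\begin{equation}\label{one}
1\leq\kappa|l|\delta\leq1+\ve .
\end{equation}
As $\Pi$ varies on the slab by at least $\ve^{-2}/2$, we have $1/(v\Pi_0)\leq4\ve^2|J|$. Thus $\kappa q\beta\leq8\ve^2|J|$. Also $|j|\beta\leq2\ve^2|J|$. All orbit segments below have length at most a fixed multiple of $|j|+\kappa q$, which is less than $k_*$ for large $n$. So Lemma \ref{drift} applies to them. In particular every $q$ consecutive returns take time $\Pi_0(1+O(\ve))$. This gives $r^{(i)}(y_u)\leq2L$, and Lemma \ref{drift}(b) gives the two distance bounds.

Let $u\in[0,L]$ with $(x_u,x_u')\in\Omega$. Write $y_u=T^ky$ and $y_u'=T^{k'}y'$, where $0\leq k,k'\leq3\kappa q$. Put $\hat\jmath=j+k'-k$. By \eqref{close} and \eqref{shadow} at stage $n+1$, the point $\tilde y_u'$ is within $3q_{n+1}^{-3}$ of $R_{\hat\jmath\alpha_{n+1}}\tilde y_u$. Since $|\hat\jmath|<q_{n+1}/2$, it follows that $\hat\jmath=j_{n+1}(y_u,y_u')$. Therefore
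\[
\hat\jmath=\hat\jmath_0+\hat lq,\qquad\text{with }\hat\jmath_0=j_n(y_u,y_u')\text{ and }\hat l\in\ZZ .
\]

We first compare $\hat l$ with $l$. The coordinates $s,s'$ are bounded on $\Omega$, so both $r^{(k)}(y)$ and $r^{(k')}(y')$ equal $u+O(1)$. Also $r^{(k')}(T^jy)=r^{(k')}(y')+O(\beta^2)$. Hence
\[
r^{(\hat\jmath)}(y_u)=r^{(j)}(y)+r^{(k')}(T^jy)-r^{(k)}(y)=r^{(j)}(y)+O(1).
\]
By Lemma \ref{linked}(b), the left side is $\Pi_0\big(\hat l(1+O(\ve))+O(\ve)\big)$ and the right side is $\Pi_0\,l\,(1+O(\ve))$. So $\hat l=l(1+O(\ve))$.

Now the cocycle identity gives
\begin{align*}
r^{(i)}(y_u')-r^{(i)}(y_u)&=r^{(i)}(T^{\hat\jmath}y_u)-r^{(i)}(y_u)+O(\beta^2)\\
&=r^{(\hat\jmath)}(T^iy_u)-r^{(\hat\jmath)}(y_u)+O(\beta^2).
\end{align*}
Split the last two sums according to $\hat\jmath=\hat\jmath_0+\hat lq$. By Lemmas \ref{drift}(b) and \ref{linked}(b), the parts of length $\hat\jmath_0$ differ by at most $\ve$. As $R_{i\alpha_{n+1}}=R_{i\beta}$, Lemma \ref{drift}(c) shows that the other parts differ by
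\[
f^{(\hat lq)}(R_{i\beta}z)-f^{(\hat lq)}(z)+O(\beta^2),\qquad z=R_{\hat\jmath_0\alpha_{n+1}}\tilde y_u .
\]
By Lemma \ref{drift}(d), $\partial_\theta f^{(q)}=v\Pi_0(1+O(\ve))$ on the region involved. So this difference equals $\hat l\,i\beta\,v\Pi_0(1+O(\ve))=l\kappa\delta(1+O(\ve))$. By \eqref{one} we conclude that $|r^{(i)}(y_u')-r^{(i)}(y_u)|=1+O(\ve)$.
\end{proof}

\begin{proposition}\label{MSJ}
The flow $\Psi$ has minimal self-joinings.
\end{proposition}

\begin{proof}
Let $\nu$ be an ergodic self-joining other than the product. For $\nu$-almost every pair, both points are $n$-good for all large $n$. By Lemmas \ref{ratner} and \ref{far}, almost every pair is then $n$-linked for all large $n$. So $\Omega$ can be chosen as in Lemma \ref{near}.

By Lemmas \ref{ratner} and \ref{near}, for almost every pair in $\Omega$ the sequence $j_n$ is eventually equal to a constant $j$. Then \eqref{close} gives $\dist(y',T_n^jy)\to0$, that is, $y'=T^jy$. By ergodicity, almost every pair satisfies $x'=\Psi_tx$ for some $t=t(x,x')$. This $t$ is unique and invariant under $\Psi\times\Psi$, so it is constant.
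\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{main}]
Parts (a) and (b) are Proposition \ref{wm}. The measures listed in (c) are ergodic self-joinings by (a). Conversely, let $\nu$ be an ergodic self-joining of $\Phi$, and apply Proposition \ref{MSJ} to its image in $B\times B$.

If the image is the product, then $\nu=\mu\times\mu$ by Lemma \ref{average} with $K=G\times G$, since $\mu\times\mu$ is ergodic. If the image is the graph of $\Psi_t$, then almost every pair satisfies $x'=g\cdot\Phi_t(x)$ for a unique $g=g(x,x')\in G$. This function is invariant, hence constant.

If $M$ is compact, any two $G$-invariant smooth probability measures are related by a $G$-equivariant diffeomorphism: in Moser's argument \cite{MO}, average the primitive over $G$. Conjugating $X$ by it gives the last assertion.
\end{proof}

\begin{proof}[Proof of Corollary \ref{galois}]
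An element of $\Aut_\mu(X)$ preserves $\mu$ by ergodicity. A Borel bijection commuting with $\Phi$ preserves the set $X^{-1}(0)$ of stationary points, so it preserves $\mu$ by Theorem \ref{main}(b). In both cases the graph is an ergodic self-joining other than the product. So the map agrees with some $g\circ\Phi_t$ almost everywhere, and everywhere if it is continuous. If $g\circ\Phi_t=\Id$, then $\Psi_t=\Id$. Hence $t=0$ by weak mixing, and $g$ is the identity.

By \cite{VE2} and \cite[Theorem 3.1]{JR}, every nontrivial factor of a twofold simple action is the algebra of sets invariant under a compact subgroup of its centralizer. The isomorphism $G\times\RR\to\Aut_\mu(X)$ is a continuous bijection of Polish groups, hence a homeomorphism. The compact subgroups of $G\times\RR$ are the closed subgroups of $G$. Distinct ones give distinct nontrivial factors, since $G$ acts freely on $M_0$ and $\dim B>0$.
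\end{proof}

\begin{proof}[Proof of Corollary \ref{msj}]
Apply Theorem \ref{main} to the trivial group. If $\nu$ is an ergodic self-joining of $\Phi_1$, then $\int_0^1(\Phi_t\times\Phi_t)_*\nu\,dt$ is an ergodic self-joining of the flow. It is the product or a graph, so by weak mixing it is ergodic for $\Phi_1\times\Phi_1$, and therefore equals $\nu$. Thus $\Phi_1$ is simple with centralizer $\RR$. This group has no nontrivial compact subgroup, so $\Phi_1$ is prime by \cite{VE2}.
\end{proof}

\section{Examples}

\begin{example}
Every compact Lie group $G$ is the Galois group of a smooth simple flow on a closed manifold of dimension $\dim G+3$. Indeed, let $B$ be a connected sum of sufficiently many copies of $S^1\times S^2$. Choose a homomorphism from the free group $\pi_1B$ to $G$ whose image meets every component. The associated principal bundle is connected, and Theorem \ref{main} applies to it.
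\end{example}

\begin{example}
Theorem \ref{main} applies to every finite subgroup of $SO(n+1)$ acting on $S^n$, $n\geq3$, with the round measure. For the binary icosahedral group acting freely on $S^3$, we get a flow whose nontrivial measurable factors are exactly its quotients on the spherical space forms lying between $S^3$ and the Poincar\'e sphere. The antipodal map of $S^4$ is an instance in which the model with $\sigma=2$ is needed.
\end{example}

\section{Appendix}

We prove Proposition \ref{flat}. The argument is a renormalization in the spirit of Masur's criterion \cite{MA}. For finite groups compare Veech \cite{VE1}.

\begin{proof}[Proof of Proposition \ref{flat}]
Let $a_k/d_k$ be the continued fraction convergents of $\alpha$. Let $A_k\in GL_2(\ZZ)$ have columns $(a_{k-1},d_{k-1})$ and $(a_k,d_k)$. In the unimodular basis $(1/d_k,0)$, $d_k(\alpha,1)$, these columns have coordinates bounded by $1$. So the vectors
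\[
\xi_k=A_k^{-1}(1/d_k,0),\qquad\zeta_k=A_k^{-1}(d_k\alpha,d_k)
\]
are bounded and have determinant $\pm1$. Pass to a subsequence on which $A_k$ is constant modulo $N$, and multiply on the right by the inverse of its first term. The vectors $\xi_k,\zeta_k$ keep the properties just stated, and now each $A_k$ fixes the punctures. So it induces an automorphism $A_{k*}$ of $\pi_1\Sigma_0$, after a choice of path to the base point.

Automorphisms of a free group preserve Haar measure on $G^{N+1}$, since Nielsen's generators do. They also preserve the set $\mathcal D$ of homomorphisms with dense image. Almost every pair of elements of a connected compact Lie group generates a dense subgroup \cite{SU}, so almost all of $\cK$ lies in $\mathcal D$. Choose a compact set $\mathcal D'\subset\mathcal D$ such that $\mathcal D-\mathcal D'$ has smaller measure than $\cK$. The set of those $\varrho$ with $\varrho\circ A_{k*}\in\mathcal D'$ infinitely often lies in $\mathcal D$, and its measure is at least that of $\mathcal D'$. Hence it contains some $\varrho\in\cK$. Along a subsequence, $\varrho\circ A_{k*}$ converges to a homomorphism $\varrho_\infty$ with dense image.

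Suppose that the flow for $\varrho$ is not ergodic. By the Peter--Weyl theorem there are a nontrivial irreducible unitary representation $\pi$ of $G$ and a nonzero measurable section $F$ of the associated flat vector bundle that is parallel in the direction $(\alpha,1)$. As the linear flow is ergodic, we may assume $|F|=1$. Parallel transport along horizontal segments acts strongly continuously on $L^2$ sections. So transport by $(s/d_k,0)$ changes $F$ by $o(1)$ in $L^2$, uniformly for $|s|\leq1$.

The pull-back $F_k$ of $F$ by $A_k$ is a unit section of the flat bundle with holonomy $\pi\circ\varrho\circ A_{k*}$. It is invariant under transport by $s\zeta_k$, and invariant up to $o(1)$ under transport by $s\xi_k$ for $|s|\leq1$. The bases $(\xi_k,\zeta_k)$ stay in a compact set of bases. Therefore every point of $\Sigma_0$ has a small disc around it, independent of $k$, on which $F_k$ is within $o(1)$ in $L^2$ of a parallel section.

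Cover loops generating $\pi_1\Sigma_0$ by finite chains of such discs. We obtain unit vectors that are moved by $o(1)$ by the holonomy of each generator. A limit of these vectors is fixed by $\pi\circ\varrho_\infty$, and hence by $\pi(G)$. This contradicts the choice of $\pi$.
\end{proof}

\end{document}
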